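\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Amp}{Amp}
\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[Ballistic Spreading in Quantum Lattice Systems]{Ballistic Spreading of Observables\\[5pt] in Quantum Lattice Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to the Lieb-Robinson bound that is stable under perturbations.
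In every dimension $d\ge2$ there is an open set of time-independent, short-range
Hamiltonians, with a fixed finite number of states per site, for which a local
observable spreads with positive speed, in all directions and for all large times,
at infinite temperature. For the same Hamiltonians the generator of the dynamics has
absolutely continuous spectrum. The set contains every weakly disordered version of
a translation invariant nearest neighbor model.
\end{abstract}
\maketitle

\section{Introduction}

The theorem of Lieb and Robinson \cite{LR} confines the time evolution of a local
observable to a cone in space-time. Nachtergaele, Ogata and Sims \cite{NOS} gave a
short proof for a large class of interactions. They deduced that the dynamics exists
in infinite volume and that correlations cannot build up faster than the cone allows.
These results and their many successors \cite{CLY} are upper bounds. They hold equally
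for systems in which nothing propagates, such as the disordered XY chain \cite{HSS}.

It is generally expected that in a chaotic system a linear cone is in fact attained.
Most of the Hilbert-Schmidt weight of an observable should reach a distance $v_Bt$,
with a \emph{butterfly velocity} $v_B>0$ \cite{RS}, and this should survive small
changes of the Hamiltonian. Such behavior has been derived in special situations.
Lower bounds on the Lieb-Robinson velocity are known for periodic XY chains
\cite{DLY}, which reduce to free fermions. Particles above a gapped ground state
\cite{BDN} also carry signals, but they say nothing about infinite temperature.
Butterfly velocities have been computed for circuits whose gates are drawn anew at each
time \cite{NVH,KRPS}, for Floquet circuits in the limit of infinite local dimension
\cite{CDC}, and for dual-unitary circuits \cite{CL}. Perturbations of the latter were
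studied by approximate methods in \cite{RMC}. For generic Hamiltonians there are theorems
on the absence of strictly local conservation laws \cite{DHM}, which do not address
propagation. To our knowledge, a positive butterfly velocity has not been proved for
any open set of Hamiltonians.

In this paper we construct such a set in every dimension $d\ge2$
(Theorem~\ref{thm:main}). The local dimension is finite and fixed, the time is
unrestricted, and the perturbation need not be translation invariant. The result
therefore gives an interacting phase in which weak disorder cannot cause many-body
localization; see \cite{Huv} for background. We also show that the generator of the
dynamics has absolutely continuous spectrum throughout this phase, a property familiar
from quasi-free systems \cite{Ara}. Both statements follow from a criterion that involves
two sites and a bounded time (Theorem~\ref{thm:crit}).

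The proof follows only the first arrival of the observable at each site. Before this
arrival the observable is the identity there, so we need no information about the
region behind the front, where the conserved energy is transported. The front can fail
locally, and we show that it goes around the failures. Three tools come from other
fields: inclusion-exclusion over fault paths, from the threshold theorem of Aliferis,
Gottesman and Preskill \cite{AGP}; the hierarchical treatment of sparse errors, as in
the work of G\'acs \cite{Gacs}; and parallel repetition for quantum interactive proofs
\cite{KW,GW}.

\subsection{The Set Up}
Throughout, $d\ge2$. For $x\in\Z^d$ let $|x|=\sum_i|x_i|$, and let $B(x,r)$ be the
closed ball in this norm. Each site carries the space $\mathbb{C}^N$. We write $\A_X$
for the observables supported in $X$, $\A$ for the quasi-local algebra, and $\tr$ for its
tracial state, which is the state at infinite temperature. Let $\mathcal H$ be the
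completion of $\A$ in the norm $\|A\|_2=\tr(A^*A)^{1/2}\le\|A\|$. It is the infinite
tensor product of copies of $\K=M_N(\mathbb C)$ along the unit vector $\Omega$ given by
the identity matrix.

Let $P_x$ be the orthogonal projection onto $\Omega$ at the site $x$, and let
$P_G=\prod_{x\in G}P_x$. Thus $P_GA$ is the part of $A$ that acts trivially on $G$.
For finite $G$ it is the average of $B^*AB$ over the unitaries $B\in\A_G$, and so
\begin{equation}\label{eq:haar}
\int\|[A,B]\|_2^2\,dB=2\|A\|_2^2-2\|P_GA\|_2^2 .
\end{equation}

The letter $\Phi$ will denote a translation invariant interaction supported on sites and
nearest neighbor edges. A \emph{perturbation} is any interaction $\Psi$ supported on finite
connected sets. We measure it by
\begin{equation}
\|\Psi\|_{(a)}=\sup_x\sum_{X\ni x}e^{a|X|}\,\|\Psi(X)\| .
\end{equation}
After enlarging supports, this norm is finite for every bounded interaction of finite
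range. If it is finite for some $a>0$, then $\Phi+\Psi$ obeys a Lieb-Robinson bound, and its
finite-volume dynamics converge in norm to a dynamics $\tau_t$ on $\A$
\cite[Theorems 2.1 and 2.2]{NOS}. This extends to a unitary group $\tau_t=e^{it\cL}$ on
$\mathcal H$. The generator $\cL$ is called the Liouvillian.

Finally, fix $0<\eta<1$. For $u\in\R^d$ with $|u|=1$ and $\rho>0$, let
\begin{equation}
\Gamma(u,\rho)=\{x\in\Z^d:\ |x-\lambda u|\le\eta\lambda\ \text{ for some }\lambda\ge\rho\}.
\end{equation}
This is the far part of a narrow cone in the direction $u$. Its points satisfy
$|x|\ge(1-\eta)\rho$.

\section{Lower Bounds on Propagation}

\subsection{The Main Result}

\begin{thm}\label{thm:main}
Let $d\ge2$ and $0<\eta<1$. There exist $N<\infty$, a translation invariant nearest
neighbor interaction $\Phi$, a self-adjoint $A\in\A_{\{0\}}$ with $\|A\|_2=1$, and
constants $a,\epsilon,v,t_0>0$ such that the following holds for the dynamics of
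$\Phi+\Psi$ whenever $\|\Psi\|_{(a)}\le\epsilon$.

\noindent {\rm i)} For every $t\ge t_0$ and every direction $u$,
\begin{equation}\label{eq:main}
\|P_{\Gamma(u,vt)}\,\tau_t(A)\|_2\le\eta .
\end{equation}

\noindent {\rm ii)} There is $\tilde A\in\mathcal H$ with $\|\tilde A-A\|_2\le\eta$ such that,
for every $k$,
\begin{equation}\label{eq:escape}
\sup_u\|P_{\Gamma(u,vt)}\,\tau_t(\tilde A)\|_2=O(t^{-k})\qquad\text{as }t\to\infty .
\end{equation}

\noindent {\rm iii)} The vector $\tilde A$ lies in the absolutely continuous subspace of $\cL$.
In particular, the absolutely continuous part of the spectral measure of $A$ has mass at
least $1-\eta^2$.
\end{thm}

By \eqref{eq:haar}, part i) is a lower bound on commutators:
\begin{equation}\label{eq:otoc}
\sup_B\|[\tau_t(A),B]\|_2^2\ge2(1-\eta^2)\qquad(t\ge t_0),
\end{equation}
where $B$ runs over local unitaries supported in $\Gamma(u,vt)$. Hence no Lieb-Robinson
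bound with velocity less than $(1-\eta)v$ can hold, even in the norm $\|\cdot\|_2$.
The same goes for any bound with a logarithmic or other sublinear cone. Part i) also
limits the speed of convergence to the thermodynamic limit. If $0\in\Lambda$ and $\Lambda$ misses
one of the sets $\Gamma(u,vt)$, then the finite-volume dynamics satisfies
$\|\tau_t(A)-\tau_t^\Lambda(A)\|\ge(1-\eta^2)^{1/2}$.

The number $N$ is very large, and we do not estimate it. We do not show that the spectrum
on the orthogonal complement of the identity is purely absolutely continuous. The case $d=1$ and
finite temperatures are not covered.

\subsection{A Finite-Size Criterion}
Let $W$ be a site or a pair of adjacent sites. An \emph{outer edge} joins $W$ to its
complement. An \emph{environment} of $W$ consists of the following data:
\begin{itemize}
\item a set of outer edges, and the tensor product $\cM$ of one copy of $\K$ for the outer
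endpoint of each;
\item a finite dimensional Hilbert space $\cE$ and a unit vector $\xi\in\cM\otimes\cE$;
\item finitely many times, and for each of them a contraction on $\cM\otimes\cE$.
\end{itemize}
Let $\cL_W$ be the sum of the commutators $[\Phi(X),\,\cdot\,]$, where $X$ is a subset of $W$
or one of the chosen edges. It is self-adjoint on $\K^{\otimes W}\otimes\cM$. We denote by
$V(t,s)$ the evolution generated by $i\cL_W$ from time $s$ to time $t$, interrupted by the
contractions whose times lie in $[s,t)$.

To \emph{split} a site is to replace it by $2d$ independent copies. Each copy has the
on-site term of $\Phi$ and is attached to just one of the $2d$ edges. No signal can pass
through a split site. For $W=\{x\}$, let $V'(t,s)$ be defined like $V(t,s)$, with $x$ split.

We call $\Phi$ \emph{$(\delta,\Delta)$-admissible} if the next two conditions hold for
all environments.

\smallskip
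\noindent (T) For adjacent sites $x,y$, for $W=\{x,y\}$, and for all $\Delta'\in[\Delta,2\Delta]$,
\[
\big\|P_y\,V(\Delta+\Delta',\Delta)\,P_y(1-P_x)\,V(\Delta,0)\,(\Omega\otimes\Omega\otimes\xi)\big\|\le\delta .
\]

\noindent (S) For $W=\{x\}$, with $\Omega'=\Omega^{\otimes 2d}$,
\[
\big\|(\langle\Omega|\otimes1)V(\Delta,0)(\Omega\otimes\xi)-(\langle\Omega'|\otimes1)V'(\Delta,0)(\Omega'\otimes\xi)\big\|\le\delta .
\]

Condition (T) expresses transmission: an observable that has just reached $x$ will reach $y$.
Condition (S) expresses screening: a signal cannot cross a site without leaving a trace there.

\begin{thm}\label{thm:crit}
There are $\delta_0>0$ and $n_*<\infty$, depending only on $d$ and $\eta$, with the following property.
Suppose that $\Phi$ is $(\delta,\Delta)$-admissible with $0<\delta\le\delta_0$, and set
\[
a=\log\frac1\delta,\qquad \epsilon=\frac1{12\Delta},\qquad v=\frac1{5\Delta},\qquad t_0=n_*\Delta .
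\]
Let $\|\Psi\|_{(a)}\le\epsilon$, and let $A\in\A_{\{0\}}$ have $\|A\|_2=1$. If
\begin{equation}\label{eq:start}
\sum_{|y|=1}\|P_y\,\tau_\Delta(A)\|_2\le\eta/2 ,
\end{equation}
then {\rm i)}, {\rm ii)} and {\rm iii)} of Theorem~\ref{thm:main} hold.
\end{thm}

We prove this in Section~\ref{sec:front}. In Section~\ref{sec:model} we construct an
admissible interaction and deduce Theorem~\ref{thm:main}.

\section{Growth of the Front}\label{sec:front}

In this section the hypotheses of Theorem~\ref{thm:crit} are in force, with $\delta\le1/2$.

\subsection{Histories and Faults}
Let $\Lambda$ be a large cube centered at the origin, and let $\partial\Lambda$ be the set of
its exterior neighbors. On $\Lambda\cup\partial\Lambda$ we keep the on-site terms of $\Phi$, the
edges of $\Phi$ that meet $\Lambda$, and the terms $\Psi(X)$ with $X\subset\Lambda$. Each site of
$\partial\Lambda$ then has a single edge. Given $t\ge2\Delta$, put $n=\lfloor t/\Delta\rfloor$.
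We divide $[0,t]$ into $n-1$ steps of length $\Delta$ and a last step, whose length lies in
$[\Delta,2\Delta)$.

For $J\subset\Lambda$ define a contraction $U^J$ as follows. Apply $P_J$. Split the sites of $J$,
with all copies in the state $\Omega$, and delete the terms of $\Psi$ that meet $J$.
Evolve for a time $\Delta$. Then project all copies onto $\Omega$, and put $\Omega$ back at the sites
of $J$. In particular, $U^\emptyset$ is the true evolution. For $I\subset\Lambda$ let
\[
\Pi_I=P_{(\Lambda\cup\partial\Lambda)\setminus I}\prod_{x\in I}(1-P_x).
\]

A \emph{history} consists of sets $I_0,\dots,I_n\subset\Lambda$ and sets
$M_s\subset E_s:=\Lambda\setminus(I_{s-1}\cup I_s)$ for $1\le s<n$. We require that $I_1$ contain
all neighbors of the origin. The set $I_s$ is the support of the observable after step $s$,
and $M_s$ marks the sites at which screening failed. For $s<n$ put
\begin{equation}
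\mathcal U_s=\Pi_{I_s}\sum_{J\subset M_s}(-1)^{|J|}\,U^{J\cup(E_s\setminus M_s)}\,\Pi_{I_{s-1}} .
\end{equation}
Let $\mathcal U_n$ be the true evolution over the last step, placed between $\Pi_{I_n}$ and
$\Pi_{I_{n-1}}$. The \emph{amplitude} of the history is the vector $\mathcal U_n\cdots\mathcal U_1A$.
For a function $f$ of the history, $\Amp(f)$ denotes the sum of the amplitudes weighted by $f$.
For $M'\subset E_s$, inclusion-exclusion gives
\begin{equation}\label{eq:resum}
\sum_{M'\subset M_s\subset E_s}\mathcal U_s=\Pi_{I_s}\sum_{J\subset M'}(-1)^{|J|}\,U^J\,\Pi_{I_{s-1}} .
\end{equation}
In particular, the unrestricted sum over $M_s$ restores the true evolution.

A history with non-zero amplitude has $I_0\subset\{0\}$. It also has the following property
for each $s<n$:
\begin{equation}\label{eq:conn}
\text{a component of $I_{s-1}\cup I_s\cup M_s$ that meets $I_s$ must meet $I_{s-1}$.}
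\end{equation}
Indeed, in each term of $\mathcal U_s$ all other sites of $\Lambda$ are split. A component, together
with the copies and boundary sites attached to it, therefore evolves as a closed system.
If the component misses $I_{s-1}$, this system starts as the identity and remains so.

For $x\in\Lambda$ and $1\le s<n$ we define $2d+1$ events, the \emph{faults at $(x,s)$}:
\begin{itemize}
\item[(a)] $x\in M_s$;
\item[(b)] for a given neighbor $y$ of $x$: $\ x\in I_s\setminus I_{s-1}$ and
$y\notin I_{s-1}\cup I_s\cup I_{s+1}$.
\end{itemize}
No fault occurs at any other point of $\Z^{d+1}$. For a set $F$ of faults, let $1_F$ be the
indicator that all of them occur.

\begin{lem}\label{lem:faults}
There is $\gamma>0$, depending only on $d$, such that for every set $F$ of faults
\[
\|\Amp(1_F)\|_2\le p^{|F|},\qquad p:=8e\,\delta^{\gamma}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:resum}, $\Amp(1_F)$ is obtained from $A$ by applying two kinds of operators in turn.
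The first kind are the sums $\sum_{J\subset M_s'}(-1)^{|J|}U^J$, where $M'_s$ lists the faults of
type (a) in $F$ at time $s$; for the last step it is the true evolution. The second kind are
products of projections $P_x$ and $1-P_x$.
Expanding the sums gives at most $2^{|F|}$ products of contractions.

To a fault $j$ at $(x,s)$ we assign a set $W_j$ and a window of steps. These are $\{x\}$ and
the step $s$ for type (a), and $\{x,y\}$ and the steps $s,s+1$ for type (b). Call a fault of type (b)
\emph{free} if no fault of type (a) in $F$ lies in $W_j$ during its window. Each fault of
type (a) prevents at most $8d$ others from being free. A greedy choice therefore gives
$F'\subset F$ with $|F'|\ge2\gamma|F|$ and the following properties. Its members are all of
type (a), or all free of type (b). Their times have the same parity. Members with equal
times lie at distance at least $5$ from each other.

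Introduce a complex variable $z_j$ for each $j\in F'$. During the window of $j$, multiply every
term $\Psi(X)$ that meets $W_j$ by $z_j$. This turns $\Amp(1_F)$ into an entire function $G(z)$,
and we must bound $G(1,\dots,1)$.

If all $|z_j|\le1/\delta$, the total factor multiplying $\Psi(X)$ has modulus at most $e^{a|X|}$.
Each $j$ then accounts for a non-self-adjoint part of the generator of norm at most $4\epsilon$,
which acts for a time at most $3\Delta$. Since $12\epsilon\Delta=1$,
\begin{equation}\label{eq:G1}
\|G(z)\|_2\le(2e)^{|F|}\qquad\text{if all }|z_j|\le1/\delta .
\end{equation}

Next let $z\in\{0,1\}^{F'}$, and let $F_0=\{j:z_j=0\}$. We claim that
\begin{equation}\label{eq:G2}
\|G(z)\|_2\le2^{|F|}\delta^{|F_0|}.
\end{equation}
Expand the alternating sums at all faults of type (a) outside $F_0$. Distinct windows do not overlap,
so it suffices to bound the operator belonging to one window by $\delta^{k}$, where $k$ is the number
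of members of $F_0$ with this window. In each step of the window, the generator is the sum of the
operators $\cL_{W_j}$ for these $j$ and of a self-adjoint remainder that acts outside all the $W_j$.
The $\cL_{W_j}$ act on disjoint tensor factors. The Lie-Trotter formula exhibits our operator as a limit of
parallel compositions, in the sense of Lemma~\ref{lem:prod}. The remainder, and all projections and
splittings outside the $W_j$, supply the common contractions.

For type (b), take $\cV_j=\K\otimes\K$ with initial vector $\Omega\otimes\Omega$. The sites of $W_j$ are not
split, because $j$ is free. Any further projection on $W_j$ in the middle of the window either repeats a
prescribed one or annihilates it. Thus the value of the $j$-th component is at most $\delta$, by (T).
For type (a), take $\cV_j=\K\oplus\K^{\otimes2d}$ with initial vector $\Omega\oplus\Omega'$.
Use the unsplit generator on the first summand and the split one on the second, and end with
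the functional $\langle\Omega|\oplus(-\langle\Omega'|)$. The value is at most $\delta$, by (S).
Lemma~\ref{lem:prod} now gives \eqref{eq:G2}.

For $J\subset F'$, let $G_J$ be the sum of the Taylor coefficients of $G$ at $0$ whose monomials contain exactly the
variables $z_j$, $j\in J$. Then $G(1,\dots,1)=\sum_JG_J$. Cauchy's estimate and \eqref{eq:G1} give
$\|G_J\|_2\le(2e)^{|F|}(2\delta)^{|J|}$. Also, $G_J$ is the alternating sum of the values of $G$ at the
indicator vectors of the subsets of $J$. So \eqref{eq:G2} gives
$\|G_J\|_2\le4^{|F|}\delta^{|F'|-|J|}$. The better of the two bounds is at most
$(4e)^{|F|}\delta^{|F'|/2}$, and summing over $J$ proves the lemma.
\end{proof}

\subsection{Growth in the Presence of Sparse Faults}
This subsection is purely geometric. A \emph{growth pattern} is a function
$T:\Z^d\to\{0,1,\dots,\infty\}$ together with a set $\cF\subset\Z^{d+1}$. We require that $T(0)=0$,
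that the sets $\{T\le s\}$ be finite and connected, and that
\begin{equation}\label{eq:rule}
T(y)\le T(x)+1\qquad\text{if }|x-y|=1\text{ and }(x,T(x))\notin\cF .
\end{equation}
We write $T_y(\rho)$ for the minimum of $T$ on $B(y,\rho)$.

Put $m=2^{d+1}$, fix an integer $C\ge\max(3600\,dm,\,60/\eta)$, and define
\[
H=40dm(6+16dC),\quad K=100mH,\quad r_0=1,\quad r_{j+1}=K2^jr_j,\quad L_j=8Cr_j .
\]
The \emph{$j$-boxes} are the translates of $[0,L_j)^{d+1}\cap\Z^{d+1}$ by $L_j\Z^{d+1}$. A $0$-box is
\emph{bad} if it meets $\cF$. A $(j+1)$-box is bad if it contains at least two bad $j$-boxes.
A site $y$ is \emph{$j$-clear} if $T_y(2r_j)<\infty$ and no bad $j$-box meets the cube of side $L_j$
centered at $(y,T_y(2r_j))$.

The next lemma says that a front which has been moving keeps moving.

\begin{lem}\label{lem:persist}
There are constants $c_j\in[1,2]$ and $C_j\in[C,2C]$ with the following property. Let $y$ be $j$-clear,
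and assume $|y|>3r_j$ if $j\ge1$. Then
\[
T_y(2r_j)-T_y(3r_j)\le C_jr_j\quad\Longrightarrow\quad T_y(r_j)-T_y(2r_j)\le c_jr_j .
\]
\end{lem}

We first note a consequence of the statement at level $j$. Write $r=r_j$. Suppose that $T(z)<\infty$, that
$T\ge T(z)-Cr$ on $B(z,5r)$, that all sites of $B(z,2r)$ are $j$-clear, and that $|z|>5r$ if $j\ge1$.
Then for every site $q$ there is $z'\in B(z,3r)$ with
\begin{equation}\label{eq:move}
T(z')\le T(z)+2r,\qquad(|z'-q|-r)_+\le(|z-q|-2r)_+ .
\end{equation}
To see this, apply the lemma to the point at distance $\min(2r,|z-q|)$ from $z$ on a shortest path to $q$.

\begin{proof}[Proof of Lemma~\ref{lem:persist}]
For $j=0$ the statement follows from \eqref{eq:rule}, with $c_0=1$ and $C_0=2C$. Assume it at level $j$, and put
\[
r=r_j,\quad R=r_{j+1},\quad\lambda=Hr,\quad\nu=R/\lambda=100m2^j,\quad w=2dL_j,\quad\mu=\frac{\lambda}{20dm}=2(6r+w).
\]
Define $C_{j+1}=(1-6m/\nu)C_j$ and $c_{j+1}=c_j+45m/\nu$. These recursions keep the constants in the stated ranges.

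Let $y$ satisfy the hypotheses at level $j+1$, and let $s=T_y(2R)$. Then $T\ge s-2CR$ on $B(y,3R)$.
The cube of side $L_{j+1}$ centered at $(y,s)$ meets at most $m$ boxes of level $j+1$. None of these is bad,
so the cube meets at most $m$ bad $j$-boxes. Hence there is a set $Z$ of at most $m$ sites such that
\begin{equation}\label{eq:clear}
B(z,2r)\subset B(y,3R),\quad T_z(2r)\le s+2CR,\quad\operatorname{dist}(z,Z)>w
\quad\Longrightarrow\quad z\text{ is $j$-clear}.
\end{equation}
For $0\le k\le2\nu$ put $\rho_k=3R-k\lambda$ and $t_k=T_y(\rho_k)$, so that $t_\nu=s$. The origin lies outside
$B(y,3R)$ and the sublevel sets of $T$ are connected. Therefore a finite value $T_y(\rho)$, with $\rho\le3R$, is attained
at a site at distance exactly $\rho$ from $y$.

\emph{Step 1: motion away from $Z$.} Call $k$ \emph{obstructed} if
$|\zeta-y|\in[\rho_k-\lambda,\rho_k+3\lambda]$ for some $\zeta\in Z$. At most $5m$ values of $k$ are obstructed. We claim that for
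unobstructed $k\ge2$ with $t_{k-1}\le s+9R$,
\begin{equation}\label{eq:straight}
t_{k-1}-t_{k-2}\le C_j\lambda\quad\Longrightarrow\quad t_k-t_{k-1}\le c_j\lambda .
\end{equation}
Divide the interval $[\rho_k,\rho_{k-2}]$ into pieces of length $r$. One of the outer $H$ pieces, say $[\rho,\rho+r]$,
has $T_y(\rho)-T_y(\rho+r)\le C_jr$. Let $x$ attain $T_y(\rho)$ with $|x-y|=\rho$. Let $y'$ be the point at distance
$2r$ from $x$ on a shortest path to $y$. Then $T_{y'}(2r)=T_y(\rho)$, and $B(y',ir)\subset B(y,\rho+(i-2)r)$ for $i=1,2,3$.
The site $y'$ is $j$-clear by \eqref{eq:clear}, since $w+2r\le\lambda$. The induction hypothesis gives
$T_y(\rho-r)-T_y(\rho)\le c_jr$. As $c_j\le C_j$, we can repeat this down to the radius $\rho_k$, and \eqref{eq:straight} follows.

\emph{Step 2: motion around $Z$.} We claim that for every $1\le k<2\nu$ with $t_k\le s+9R$,
\begin{equation}\label{eq:detour}
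t_k-t_{k-1}\le9\lambda\quad\Longrightarrow\quad t_{k+1}-t_k\le9\lambda .
\end{equation}
Let $x$ attain $t_k$ with $|x-y|=\rho_k$. Let $y'$ be the point at distance $2\lambda$ from $x$ on a shortest path to $y$.
Then $T\ge t_k-9\lambda$ on $B':=B(y',3\lambda)$. It suffices to show that $T_{y'}(\lambda)\le t_k+9\lambda$.

Follow a path in $\{T\le t_k\}$ from $x$ toward the origin until it is at distance $\lambda/4$ from $x$.
Some coordinate, say the $i$-th, takes at least $\lambda/(4d)>m(2\mu+1)$ values along the way. So there is
$x^*\in B(x,\lambda/4)$ with $T(x^*)\le t_k$ and $|x_i^*-\zeta_i|>\mu$ for all $\zeta\in Z$.
Choose a coordinate $l\ne i$; this is where $d\ge2$ is used. By the same count, there is $y^*\in B(y',\lambda/4)$ with
$|y_l^*-\zeta_l|>\mu$ for all $\zeta\in Z$.

Join $x^*$ to $y^*$ by a shortest path that changes the $i$-th
coordinate last. This path stays in $B(y',5\lambda/2)$, keeps a distance greater than $\mu$ from $Z$,
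and has length at most $5\lambda/2$. Choose points $q_0=x^*,\dots,q_h=y^*$ on it with $|q_{b+1}-q_b|\le r$ and $h\le3\lambda/r$.
Let $(z,b)$ minimize
\[
\Theta(z,b)=T(z)-3rb+\tfrac C5\,(|z-q_b|-r)_+\qquad(z\in B',\ 0\le b\le h).
\]
The minimum is at most $\Theta(x^*,0)\le t_k$. Hence $T(z)\le t_k+9\lambda$ and
$|z-q_b|\le r+90\lambda/C\le r+\mu/2$. It follows that $B(z,5r)\subset B(q_b,\mu-w)$. This ball lies in $B'$, and
its distance from $Z$ exceeds $w$. By \eqref{eq:clear}, all sites of $B(z,2r)$ are $j$-clear. By minimality, $T\ge T(z)-Cr$ on $B(z,5r)$.

If $b<h$, then \eqref{eq:move} with $q=q_{b+1}$ gives $\Theta(z',b+1)\le\Theta(z,b)-r$, which is impossible.
So $b=h$. Then $z\in B(y',\lambda)$, and \eqref{eq:detour} is proved.

\emph{Step 3: conclusion.} There is an unobstructed $k\in[2,\nu]$ with $t_{k-1}-t_{k-2}\le C_j\lambda$. Otherwise we would have
\[
t_\nu-t_0>(\nu-1-5m)\,C_j\lambda\ge C_{j+1}R,
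\]
contrary to the hypothesis. For this $k$, \eqref{eq:straight} gives $t_k-t_{k-1}\le9\lambda$. By \eqref{eq:detour}
and induction, all later increments are at most $9\lambda$, and all $t_k$ are at most $s+9R$. By \eqref{eq:straight} again,
the increments with unobstructed index greater than $\nu$ are at most $c_j\lambda$. Therefore
$t_{2\nu}-t_\nu\le c_jR+45m\lambda=c_{j+1}R$.
\end{proof}

We now apply this to histories. Put $\ell_0=0$ and $\ell_j=\lceil8d/\eta\rceil L_j$ for $j\ge1$. Let $\cB_j$ be the
set of $j$-boxes contained in
\[
D_j=\{(x,s):\ \ell_j/2\le|x|\le2\ell_{j+1},\ |s|\le4\ell_{j+1}\}.
\]
Every point lies in at most two of the sets $D_j$. For a given history, badness of boxes refers to the set $\cF_0$ of
points at which a fault occurs.

\begin{lem}\label{lem:reach}
Let $n>4\ell_1+1$. Suppose that a history has non-zero amplitude and that no box in any $\cB_j$ is bad.
Then $I_n$ meets $\Gamma(u,vt)$ for every direction $u$.
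\end{lem}

\begin{proof}
Suppose that $I_n$ misses $\Gamma=\Gamma(u,vt)$. Let $S_0=\{0\}$. For $1\le s<n$, let $S_s$ be the component of the origin in
$S_{s-1}\cup I_s\cup M_s$. By \eqref{eq:conn} and induction, $I_s\subset S_s$. Let $T(x)$ be the first $s$ with $x\in S_s$,
and $T(x)=\infty$ if there is none. Let $\cF_1$ be the set of points $(x,n-1)$ such that $x$ has a neighbor outside $\Gamma$.

Then $T$ and $\cF=\cF_0\cup\cF_1$ form a growth pattern. Indeed, \eqref{eq:rule} holds at the origin by our
requirement on $I_1$. If $T(x)=s\ge1$, then $x\in M_s$ or $x\in I_s\setminus I_{s-1}$. A neighbor $y$ with $T(y)>s+1$ lies outside
$I_{s-1}\cup I_s\cup I_{s+1}$, unless $s=n-1$ and $y\notin\Gamma$. So $(x,s)\in\cF$ whenever such a neighbor exists.

Rounding the coordinates of $\lambda u$ toward zero, for $\lambda\ge0$, gives a nearest neighbor path $\pi(k)$, $k\ge0$, with
$|\pi(k)|=k$ and $|\pi(k)-ku|\le2d$. Put $r(k)=r_j$ for $\ell_j\le k<\ell_{j+1}$, and consider
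\[
\Theta(z,k)=T(z)-3k+\tfrac C5\,(|z-\pi(k)|-r(k))_+ .
\]
Only finitely many $z$ have $T(z)<\infty$, and $r(k)\le k/2$ for $k\ge2$. So $\Theta$ attains its minimum at some $(z,k)$.
This minimum is at most $\Theta(0,0)=0$. With $r=r(k)=r_j$, we get
\[
T(z)\le3k,\qquad|z-\pi(k)|\le r+15k/C,\qquad T\ge T(z)-Cr\ \text{ on }B(z,5r).
\]

We check that all sites of $B(z,2r)$ are $j$-clear. The points $(x,s)$ of the $j$-boxes relevant to this question satisfy
\[
|x-\pi(k)|\le15k/C+2dL_j,\qquad|s|\le3k+2L_j .
\]
If $j=0$, these boxes belong to $\cB_0$, and they miss $\cF_1$ because $n-1>4\ell_1$. If $j\ge1$, then
$|x-\pi(k)|\le\eta k/2$ and $|s|\le4k$. So the boxes belong to $\cB_j$, and also $|z|>5r$. If one of their points has $s=n-1$, then
$k\ge(n-1)/4\ge vt$. In that case all neighbors of $x$ are within $\eta k/2+2d+1\le\eta k$ of $ku$, so they lie in $\Gamma$.
Again the boxes miss $\cF_1$. In both cases none of them is bad for $\cF$.

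Now \eqref{eq:move} with $q=\pi(k+r)$ gives $\Theta(z',k+r)\le\Theta(z,k)-r$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:crit}}
Amplitudes are not probabilities, so a union bound is not available. We use inclusion-exclusion instead, as in \cite{AGP}.
A function of finitely many fault indicators, regarded as free Boolean variables, has a unique expansion $f=\sum_Fc_F1_F$. Put
\[
[f]_q=\sum_F|c_F|\,q^{|F|}.
\]
By Lemma~\ref{lem:faults}, $\|\Amp(f)\|_2\le[f]_p$. The quantity $[\,\cdot\,]_q$ is multiplicative on functions of disjoint sets of variables.
If $q\le1$ and each variable occurs in at most two of the functions $f_i$, then
\begin{equation}\label{eq:overlap}
\Big[\prod_if_i\Big]_{q^2}\le\prod_i[f_i]_q .
\end{equation}
We take $q=\sqrt p$, which tends to zero with $\delta$.

Let $b_Q$ be the indicator that the box $Q$ is bad. For a $0$-box,
$[b_Q]_q\le\beta_0:=(1+q)^{(2d+1)L_0^{d+1}}-1$. A $(j+1)$-box $Q$ consists of $m_j=(K2^j)^{d+1}$ boxes of level $j$. In terms
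of the elementary symmetric polynomials $e_k$ of their indicators,
\[
b_Q=\sum_{k\ge2}(-1)^k(k-1)\,e_k .
\]
Since $\sum_{k\ge2}(k-1)/k!=1$, this gives $[b_Q]_q\le\beta_{j+1}:=(m_j\beta_j)^2$, provided that $m_j\beta_j\le1$.
Set $\theta=\beta_0\prod_{i\ge0}m_i^{2^{-i}}$. If $\theta\le1$, then by induction $\beta_j\le\theta^{2^j}$ and $m_j\beta_j\le1$ for all $j$.
Note that $\theta\to0$ as $\delta\to0$.

Let $g_j$ be the product of $1-b_Q$ over $Q\in\cB_0\cup\dots\cup\cB_{j-1}$, with $g_0=1$. Put
$\sigma_j=\sum_{i\ge j}|\cB_i|\beta_i$. For $k>j$, the difference $g_k-g_j$ is a signed sum of products of distinct $b_Q$,
each containing a box of level at least $j$. By \eqref{eq:overlap},
\begin{equation}\label{eq:tail}
\|\Amp(g_k-g_j)\|_2\le\sigma_je^{\sigma_0}\le\epsilon_j:=\eta\,2^{-2^j}.
\end{equation}
The last inequality holds for all $j$ if $\delta_0$ is small enough, because $|\cB_i|$ grows only exponentially in $i$.
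For fixed $\Lambda$ and $n>4\ell_1+1$, Lemma~\ref{lem:reach} shows that $P_{\Gamma(u,vt)}\Amp(g_k)=0$ for all large $k$. Hence
\begin{equation}\label{eq:finite}
\|P_{\Gamma(u,vt)}\Amp(g_j)\|_2\le\epsilon_j .
\end{equation}

We now let $\Lambda\uparrow\Z^d$. The function $g_j$ depends only on the history up to step $n_j=4\ell_j+1$, in a bounded region.
For $n>n_j$, \eqref{eq:resum} writes $\Amp(g_j)$ as a finite sum whose number of terms does not depend on $\Lambda$.
Each term is a product of local projections, the projection $P_{\partial\Lambda}$, and finite-volume evolutions with a fixed finite set of split sites.
After step $n_j$ only the true evolution and $P_{\partial\Lambda}$ occur. The evolutions converge strongly by \cite[Theorem 2.2]{NOS}, the boundary
terms being negligible by the Lieb-Robinson bound. Also $P_{\partial\Lambda}\to1$ strongly. Therefore
$\Amp(g_j)\to\tau_t(A_j)$, where $A_j\in\mathcal H$ does not depend on $t$. In particular,
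\[
A_0=\tau_{-\Delta}\Big(\prod_{|y|=1}(1-P_y)\,\tau_\Delta(A)\Big),
\]
so $\|A-A_0\|_2\le\eta/2$ by \eqref{eq:start}. In the limit, \eqref{eq:tail} and \eqref{eq:finite} become
\[
\|A_k-A_j\|_2\le\epsilon_j\quad(k>j),\qquad
\|P_{\Gamma(u,vt)}\tau_t(A_j)\|_2\le\epsilon_j\quad(n>\max(n_j,n_1)).
\]

The case $j=0$ proves i), with $n_*=n_1+1$. The sequence $A_j$ converges to some $\tilde A$, and
$\|\tilde A-A\|_2\le\eta$. For $j\ge1$ and $n_j<n\le n_{j+1}$, the left side of \eqref{eq:escape} is at most $2\epsilon_j$. Since
$\log n_{j+1}=O(j^2)$, this proves ii).

For iii), let $B$ be a local observable. For large $t$ we have $B=P_{\Gamma(u,vt)}B$. By ii), the sequence
$\langle B,\tau_k(\tilde A)\rangle$, $k\ge0$, is square summable. Let $E$ be the spectral resolution of the unitary $\tau_1$.
By the theorem of F.\ and M.\ Riesz, the measure $\langle B,E(\cdot)\tilde A\rangle$ on the circle is absolutely continuous.
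Local observables are dense, so $E(S)\tilde A=0$ for every null set $S$. The map $\lambda\mapsto e^{i\lambda}$ takes null sets to null sets.
Hence $\tilde A$ is in the absolutely continuous subspace of $\cL$. \qed

\section{An Admissible Interaction}\label{sec:model}

We consider interactions of the form
\begin{equation}\label{eq:model}
\Phi(\{x\})=h,\qquad\Phi(\{x,x+e\})=g\,A_e\otimes A_{-e},
\end{equation}
where $e$ runs over the $2d$ unit vectors, and $h$ and $A_e$ are self-adjoint matrices with $\|A_e\|\le3$.
The matrix $h$ will be a long ladder of degenerate levels, and the $A_e$ will be random band matrices in its eigenbasis.
Such matrices are known to be asymptotically free \cite{Voi,Shl}. We take $g$ small and $\Delta=g^{-5/2}$,
which is beyond the time scale $g^{-2}$ of the weak coupling limit \cite{Dav}.

\begin{lem}\label{lem:model}
For every $\delta>0$ there are $N$, $\Delta$, a $(\delta,\Delta)$-admissible interaction of the form \eqref{eq:model},
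and a self-adjoint $A\in\K$ with $\|A\|_2=1$, such that
\begin{equation}\label{eq:init}
\|P_y\,V(\Delta,0)(A\otimes\Omega\otimes\xi)\|\le\delta
\end{equation}
for all adjacent sites $x,y$ and all environments of $\{x,y\}$. Here $A$ is placed at $x$.
\end{lem}

A contraction on a finite dimensional space is a convex combination of unitaries. We may therefore assume that the
environment applies only unitaries. We pass to the interaction picture with respect to these unitaries and the
on-site terms in $W$, and we keep the symbols $V$ and $V'$. Let $A_e^l(s)$ and $A_e^r(s)$ be left and right multiplication by $A_e(s)=e^{-ish}A_ee^{ish}$.
The generator $\cL(s)$ is then a sum of terms
\begin{equation}\label{eq:gen}
g\big(A_e^l(s)\otimes A_{-e}^l(s)-A_e^r(s)\otimes A_{-e}^r(s)\big),\qquad
g\big(A_e^l(s)\otimes B(s)-A_e^r(s)\otimes B'(s)\big).
\end{equation}
The first belongs to the edge inside $W$, and there is one of the second kind for each outer edge. The operators $B(s)$ and $B'(s)$ depend on the edge.
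They act on $\cM\otimes\cE$, are self-adjoint and piecewise constant, and have norm at most $3$.

\subsection{Estimates in Fock Space}
We first replace $\K$ by the full Fock space $\mathfrak F$ over $\bigoplus_eL^2(\R)$, with vacuum $\Omega$.
We refer to elementary tensors as \emph{words} and to their factors as \emph{letters}. Let $l(f)$ and $r(f)$ attach the letter $f$
at the left and at the right end of a word. Let $f_{e,s}$ be the indicator of $[s,s+1]$ in the $e$-th summand, and put
\[
A_e^l(s)=l(f_{e,s})+l(f_{e,s})^*,\qquad A_e^r(s)=r(f_{e,s})+r(f_{e,s})^* .
\]
These operators have norm $2$. Hence $\|\cL(s)\|\le\kappa g$ with $\kappa=48d$.

\begin{lem}\label{lem:fock}
In this model, with $\Delta=g^{-5/2}$ and $A=f_{e,0}$ for any fixed $e$, the norms in {\rm (T)}, {\rm (S)} and \eqref{eq:init} are $O(g^{1/2})$ as $g\to0$,
uniformly in the environment and in $\Delta'$.
\end{lem}

\begin{proof}
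Let $Q_x^+(s)$ project onto the words at $x$ whose letters are all supported in $[s,\infty)$. Define $Q_x^-(s)$ in the same way with $(-\infty,s]$.
The empty word is included in both. The projection $Q_x^+(s)$ decreases in $s$ and commutes with $\cL(s')$ for $s'\ge s$.
So a letter that lies in the past can never be removed.

Call a vector \emph{$s$-adapted} if all its letters lie in $(-\infty,s+1]$. The evolution from $s$ to $s'$ maps $s$-adapted vectors
to $s'$-adapted ones, and the projections $P$ and $Q^+$ preserve adaptedness. The operator $Q_x^+(s)-P_x$ annihilates $(s-1)$-adapted vectors. Let $\psi(s)$ be the evolution of
the vacuum tensored with $\xi$. Since $\|V(s,s-1)-1\|\le\kappa g$,
\begin{equation}\label{eq:virtual}
\|(Q_x^+(s)-P_x)\,\psi(s)\|\le\kappa g .
\end{equation}
For $s\le1$ this follows by comparison with $\psi(0)$.

\emph{Transmission.} Let $y=x+e$, and let $\phi$ be $s$-adapted with $Q_x^+(s)\phi=0$. We claim that for small $g$
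\begin{equation}\label{eq:drain}
\|Q_y^+(s+3)\,V(s+3,s)\,\phi\|^2\le(1-g^2)\,\|Q_y^+(s)\phi\|^2 .
\end{equation}
The left side does not change if we replace $\phi$ by $Q_y^+(s)\phi$, so we assume that these vectors are equal.
Let $\Pi$ project onto the words at $y$ that have at least one letter in the subspace $L^2([s+2,s+3])$ of the summand $-e$. Then
$\Pi\le1-Q_y^+(s+3)$ and $\Pi\phi=0$.

In $\Pi\cL(s')\phi$, only creation at $y$ by the edge $\{x,y\}$ contributes, and only for $s'>s+1$.
At such times annihilation at $x$ gives zero. With $\tilde f_{s'}$ the restriction of $f_{-e,s'}$ to $[s+2,s+3]$, we get
\[
\Pi\int_s^{s+3}\cL(s')\phi\,ds'=g\int_{s+1}^{s+3}\big(l(f_{e,s'})\otimes l(\tilde f_{s'})-r(f_{e,s'})\otimes r(\tilde f_{s'})\big)\phi\,ds' .
\]
The two integrals on the right are orthogonal. Indeed, the words of $\phi$ at $x$ are non-empty, so the first letter at $x$ lies in
$[s+1,\infty)$ for one integral and in $(-\infty,s+1]$ for the other. Each integral has squared norm
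\[
\|\phi\|^2\int_{s+2}^{s+3}\!\int_\R(1-|\alpha-\alpha'|)_+^2\,d\alpha'\,d\alpha=\tfrac23\|\phi\|^2 .
\]
Therefore $\|\Pi V(s+3,s)\phi\|\ge(\sqrt{4/3}\,g-5\kappa^2g^2)\|\phi\|\ge g\|\phi\|$, which proves \eqref{eq:drain}.

The hypotheses on $\phi$ are preserved by the evolution. Iterating \eqref{eq:drain}, we obtain
\begin{equation}\label{eq:decay}
\|P_yV(s',s)\phi\|\le(1-g^2)^{\lfloor(s'-s)/3\rfloor/2}\,\|\phi\| .
\end{equation}
By \eqref{eq:virtual}, the vector $P_y(1-P_x)\psi(\Delta)$ is within $\kappa g$ of $\phi=P_y(1-Q_x^+(\Delta))\psi(\Delta)$. So \eqref{eq:decay}
bounds the norm in (T) by $O(g)$. For \eqref{eq:init}, note that $Q_x^+(1)$ annihilates the initial vector. At time $1$ the evolved vector is therefore within $\kappa g$ of
one to which \eqref{eq:decay} applies. This again gives $O(g)$.

\emph{Screening.} At the split site, the $e$-th copy receives only letters from the $e$-th summand. We restrict to this invariant subspace, and we write
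$\cL'(s)$ for the generator and $P,Q^\pm$ for the products of the projections over all copies.
Let $J$ be the contraction that maps $\Omega$ to $\Omega'$, maps a single letter of the $e$-th summand to the same letter in the $e$-th copy,
and annihilates all longer words. For a unit vector $\xi'\in\cM\otimes\cE$, put $\chi(s)=V'(\Delta,s)^*(\Omega'\otimes\xi')$.
The inner product of $\xi'$ with the vector in (S) equals
\[
\langle\chi(s),J\psi(s)\rangle\Big|_0^\Delta=i\int_0^\Delta\langle\chi(s),D(s)\psi(s)\rangle\,ds,\qquad D(s)=J\cL(s)-\cL'(s)J .
\]
The operator $D(s)$ intertwines both $Q^+(s)$ and $Q^-(s+1)$, and $D(s)P=0=PD(s)$. Moreover, $Q^-(s+1)\psi(s)=\psi(s)$ and
$Q^+(s)\chi(s)=\chi(s)$. So the integrand equals
\[
\big\langle(Q^-(s+1)-P)\chi(s),\ D(s)\,(Q^+(s)-P)\psi(s)\big\rangle .
\]
The proof of \eqref{eq:virtual}, with time reversed, gives $\|(Q^-(s+1)-P)\chi(s)\|\le\kappa g$. Since $\|D(s)\|\le2\kappa g$,
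the norm in (S) is at most $2\kappa^3g^3\Delta=2\kappa^3g^{1/2}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:model}}
Fix $g$ so that the three norms in Lemma~\ref{lem:fock} are at most $\delta/2$. We construct a sequence of matrices $h,A_e$, with $\|A_e\|\le3$,
such that for every $k$ and all $e_1,\dots,e_k$,
\begin{equation}\label{eq:moments}
\tr\big(A_{e_1}(s_1)\cdots A_{e_k}(s_k)\big)\longrightarrow\langle\Omega,A^l_{e_1}(s_1)\cdots A^l_{e_k}(s_k)\Omega\rangle
\end{equation}
uniformly on $[0,3\Delta]^k$.

Let $\ell=3\Delta+2$, and let $\varphi_1,\varphi_2,\dots$ be a real orthonormal basis of $L^2(\R/\ell\Z)$.
Let $G_{e,i}$ be independent GUE matrices of size $N_2$, normalized so that $\mathbb E\tr G_{e,i}^2=1$. Define continuous $\ell$-periodic functions
\[
a_e(s)=\sum_{i=1}^{N_3}\Big(\int_s^{s+1}\varphi_i\Big)G_{e,i}.
\]
The vector of coefficients has length at most one. Almost surely, as $N_2\to\infty$, the $G_{e,i}$ converge in moments to a free semicircular family,
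and the norm of each fixed linear combination with a unit vector of coefficients tends to $2$ \cite{Voi,AGZ}. Using a $\frac14$-net in the unit sphere of $\R^{N_3}$,
we get $\sup_s\|a_e(s)\|\le3$ for large $N_2$. Fix such a realization.

On $\mathbb C^{N_1}\otimes\mathbb C^{N_2}$, put
\[
h=\frac{2\pi}{\ell}\sum_{k=1}^{N_1}k\,|k\rangle\langle k|\otimes1,\qquad
A_e=\sum_{k,k'=1}^{N_1}|k\rangle\langle k'|\otimes\frac1\ell\int_0^\ell a_e(s)\,e^{-2\pi i(k-k')s/\ell}\,ds .
\]
Then $A_e(s)$ is the block Toeplitz matrix with symbol $a_e(\,\cdot-s)$, and $\|A_e\|\le3$. As $N_1\to\infty$, the left side of \eqref{eq:moments} converges uniformly to
\[
\frac1\ell\int_0^\ell\tr\big(a_{e_1}(s-s_1)\cdots a_{e_k}(s-s_k)\big)\,ds .
\]
This is immediate for trigonometric polynomials, and it follows for continuous symbols by uniform approximation.
Next let $N_2\to\infty$, and then $N_3\to\infty$. The integrand converges uniformly to the moment of a semicircular family with covariance
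$\delta_{e_ie_j}(1-|s_i-s_j|)_+$. This is the right side of \eqref{eq:moments}. A diagonal sequence gives the required matrices.

Now expand the squares of the three norms in Dyson series, using \eqref{eq:gen} and $P_x=|\Omega\rangle\langle\Omega|$. Take $A=A_e$ in \eqref{eq:init}.
In both models, left and right operators commute and agree on $\Omega$. So each term is an integral of a product of moments as in \eqref{eq:moments},
multiplied by an expectation of a product of the operators $B,B'$. The latter is the same in both models. The terms of order $k$ are bounded in total by
$c^k/k!$, where $c$ does not depend on $N$, on $\Delta'$, or on the environment. Hence the three norms converge to their values in Fock space,
uniformly in $\Delta'$ and in the environment. Since $\|A_e\|_2\to1$, a late member of the sequence satisfies the lemma with $A=A_e/\|A_e\|_2$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
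Let $\delta=\min(\delta_0,\eta/(8d))$. Take $\Phi$, $\Delta$ and $A$ from Lemma~\ref{lem:model}, and take $a,\epsilon,v,t_0$ from Theorem~\ref{thm:crit}.
It remains to check \eqref{eq:start}. Let $|y|=1$. By Duhamel's formula, deleting the terms of $\Psi$ that meet $\{0,y\}$ changes $\tau_\Delta(A)$ by at most
$4\Delta e^{-a}\epsilon\le\delta$ in $\|\cdot\|_2$. After this deletion, the Lie-Trotter formula shows that in each finite volume the rest of the system is a limit of environments
of $\{0,y\}$. So \eqref{eq:init} gives $\|P_y\tau_\Delta(A)\|_2\le2\delta$. The sum over $y$ is at most $4d\delta\le\eta/2$. \qed

\appendix
\section{}

Here we prove the product estimate used in Lemma~\ref{lem:faults}. It is a form of parallel repetition for quantum interactive proofs \cite{KW},
and the proof by semidefinite duality follows \cite{GW}.

All Hilbert spaces in this appendix are finite dimensional. Given a vector $\omega\in\cV$ and operators $G_1,\dots,G_k$ on $\cV\otimes\cM$, define their \emph{value} by
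\[
\vartheta=\sup\|G_kR_k\cdots G_2R_2\,G_1(\omega\otimes\xi)\| .
\]
The supremum is over all spaces $\cE$, unit vectors $\xi\in\cM\otimes\cE$, and contractions $R_i$ on $\cM\otimes\cE$.
The \emph{parallel composition} of several such systems, with the same $k$, is given by $\bigotimes_j\omega_j$ and the operators $\bigotimes_jG_{j,i}$.
Its contractions act jointly on all the $\cM_j$ and on $\cE$.

\begin{lem}\label{lem:prod}
The value of a parallel composition is at most the product of the values of its components.
\end{lem}

\begin{proof}
For a single system, consider the problem of maximizing $\Tr G_k\rho_kG_k^*$ over positive operators $\rho_i$ on $\cV\otimes\cM$, subject to
\[
\Tr_\cM\rho_1=|\omega\rangle\langle\omega|,\qquad\Tr_\cM\rho_{i+1}=\Tr_\cM G_i\rho_iG_i^* .
\]
The problem is feasible. Two purifications of the same operator on $\cV$ differ by a unitary on the purifying space.
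So every feasible point is realized by some $\xi$ and unitaries $R_i$, and the maximum is at most $\vartheta^2$.

The dual problem is to minimize $\langle\omega,Z_1\omega\rangle$ over self-adjoint operators $Z_i$ on $\cV$, subject to $Z_{k+1}=1$ and
\begin{equation}\label{eq:dual}
G_i^*(Z_{i+1}\otimes1)G_i\le Z_i\otimes1\qquad(1\le i\le k).
\end{equation}
It is strictly feasible, so its infimum equals the maximum above. Every solution of \eqref{eq:dual} has $Z_i\ge0$.

Choose a nearly optimal solution $Z_{j,i}$ for each component. Inequalities between positive operators are preserved by tensor products.
Hence the operators $Z_i=\bigotimes_jZ_{j,i}$ satisfy \eqref{eq:dual} for the parallel composition.
A contraction on the remaining factors does not increase the expectation of $Z_i\otimes1$.
The squared value of the composition is therefore at most $\prod_j\langle\omega_j,Z_{j,1}\omega_j\rangle$, and the lemma follows.
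\end{proof}

\end{document}
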